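\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{Lcor}[Lthm]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\cI{\mathcal I}
\def\cO{\mathcal O}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ini}{in}

\title[Birational torsion on hypersurfaces of degree at least four]{Finite order birational automorphisms of Fano hypersurfaces of degree at least four}
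\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a very general complex hypersurface of degree $d\geq 4$ and large dimension, a finite order birational automorphism has order at most two, and is trivial if $d\geq 6$. The method also applies to covers that are not Galois. If $p$ is prime, $d\geq 2p$ and the dimension is large, then every dominant rational map of degree less than $p$ from such a hypersurface, to any variety, is birational.
\end{abstract}

\maketitle

Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d$ and dimension $n\geq 3$. If $d=3$, projection from any point of $X$ produces a birational involution. For $d\geq 4$ one hopes that $\Bir(X)$ is trivial. This is known when the degree is close to the dimension. Indeed, $\Aut(X)$ is trivial by Matsumura and Monsky \cite{MM}, and $\Bir(X)=\Aut(X)$ holds for $d\geq n+2$ by classical results, for $d=n+1$ by birational superrigidity (see \cite{Kol19}), and for $d=n\geq 14$ by Pukhlikov \cite{Puk}.

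For smaller degrees, Chen, Ji and Stapleton \cite{CJS} studied the torsion of $\Bir(X)$ by combining specialization with Koll\'ar's degeneration to characteristic $p$ \cite{Kol95}. They proved that all torsion is $p$-primary when $d\geq p\lceil (n+3)/(p+1)\rceil$, with $n$ even if $p=2$. They deduced that there is no torsion when $d\geq 5\lceil (n+3)/6\rceil$. These bounds grow linearly with $n$. For the rationality problem the dependence on $n$ has recently been removed. After Schreieder's logarithmic bound \cite{Sch}, stable irrationality was proved for all $d\geq 5$ by Hotchkiss \cite{Hot} and for $d=4$ by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}. Stable irrationality does not by itself restrict the torsion of $\Bir(X)$, since a stably irrational variety can be ruled.

Our main result replaces the bound of \cite{CJS} by $d\geq 2p$, lowers the possible orders from $p^r$ to $p$, and extends the statement from Galois covers to arbitrary covers of small degree.

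\begin{Lthm}\label{thm:main}
Let $p$ be a prime and let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d\geq 2p$. Assume that $n$ is in the following range:
\[
\begin{array}{c|cc}
 & d=2p & d>2p\\ \hline
p=2 & n\geq 63 & n\geq 9\\
p\text{ odd} & n\geq 3p+16 & n\geq p+4
\end{array}
\]
\begin{enumerate}
\item Every finite order element of $\Bir(X)$ has order $1$ or $p$.
\item Every dominant rational map $X\dashrightarrow W$ of degree less than $p$ is birational.
\end{enumerate}
\end{Lthm}

The primes $2$ and $3$ give information in every degree $d\geq 4$.

\begin{Lcor}\label{cor:torsion}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d$.
\begin{enumerate}
\item If $d=4$ and $n\geq 63$, or if $d\in\{5,6\}$ and $n\geq 9$, then every finite subgroup of $\Bir(X)$ is an elementary abelian $2$-group.
\item If $d=6$ and $n\geq 25$, or if $d\geq 7$ and $n\geq 2$, then $\Bir(X)$ is torsion-free.
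\end{enumerate}
\end{Lcor}

A birational involution is the same thing as a rational map of degree two. Part (2) of Theorem~\ref{thm:main} is therefore a quantitative form of the absence of involutions, and here the largest available prime is the best one.

\begin{Lcor}\label{cor:degree}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d$, where $7\leq d\leq n$, and let $p$ be the largest prime less than $d/2$. Every generically finite dominant rational map from $X$ is either birational or of degree at least $p$. In particular, the degree of irrationality of $X$ is at least $p$.
\end{Lcor}

Here $p>d/4$, and $p/d\to 1/2$ as $d\to\infty$. Projection from a point of $X$ has degree $d-1$, so the bound has the right order of magnitude, uniformly in $n$. The bounds of Chen and Stapleton \cite{CS} and Fiammengo \cite{Fia} concern ruled targets and conic bundles, and require $d$ to grow linearly with $n$.

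\begin{remark}
We do not prove that $\Bir(X)$ is torsion-free for all $d\geq 4$. Apart from the finitely many pairs $(n,d)$ left out of Corollary~\ref{cor:torsion}, what remains is to exclude involutions on quartics and quintics. The remark at the end of \S\ref{sec:applications} explains why our construction cannot do this. We also do not exclude elements of infinite order. The lower bounds on $n$ have not been optimized.
\end{remark}

The proof has two steps. In characteristic $0$, we degenerate $X$ so that one component $Z$ of the limit is fibered in hypersurfaces of degree $p$ over a variety $Y$ of general type. This is a version in high codimension of Mori's construction \cite{Mor}. We then reduce only the generic fiber of $Z\to Y$ to characteristic $p$, where it becomes a quasilinear hypersurface $\sum \mu_jU_j^p=0$. Totaro \cite{Tot} showed that an anisotropic quasilinear quadric of first Witt index one has no rational self-map except the identity; see Scully \cite{Scu} for quasilinear hypersurfaces of degree $p$. Lemma~\ref{lem:key} is a metric version of this phenomenon. For finite groups of \emph{regular} automorphisms of anisotropic quadrics, compare \cite{BZ,SV}. To reach $d=2p$ we use a Segre embedding and weighted products of $2\times 2$ minors, a device that appears for quartics in \cite{BBPZ}. Our use of traces of holomorphic forms follows \cite{GP,BDELU}.

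\medskip
\noindent\textbf{Notation.} We fix a prime $p$ and set $N=n+1$ and $r=\max(1,p-2)$. We fix an absolute value $|\cdot|$ on $\CC$ extending the $p$-adic one, with residue field $k$. The words \emph{small} and \emph{ball} refer to this absolute value. A ball in $\CC^s$ contains points whose coordinates are algebraically independent over any given countable field, so it contains very general points. A monomial is \emph{reduced} if all its exponents are less than $p$. A function field is \emph{ruled} if it has the form $T(\tau)$ with $\tau$ transcendental over $T$ and $T$ containing the ground field.

\medskip
\noindent\textbf{Outline.} In \S\ref{sec:specialization} we construct the degeneration and reduce Theorem~\ref{thm:main} to three properties of $Z$. In \S\ref{sec:fiber} we prove these properties when the generic fiber of $Z\to Y$ is $p$-adically close to a suitable diagonal hypersurface. In \S\ref{sec:applications} we construct $Y$, first for $d>2p$ and then for $d=2p$, and deduce the results above.

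\section{Specialization to the normal cone}\label{sec:specialization}

\begin{construction}\label{con:main}
Let $Y\subset\PP^N$ be a smooth irreducible subvariety of dimension $g\geq 2$ and codimension $m\geq p$. Let $\widetilde\PP$ be the blowup of $\PP^N$ along $Y$, with exceptional divisor $E$ and hyperplane class $H$. We assume:
\begin{equation}\label{eq:assumption}
\cI_Y(a)\text{ is globally generated for some }a\leq d/p,\text{ and }dH-pE\text{ is big.}
\end{equation}
Bigness is automatic if $d>pa$. Choose general forms $F_i\in H^0(\cI_Y^i(d))$ for $0\leq i\leq p$. Choose also a form $F'$ of degree $d$ whose coefficients are algebraically independent over the field generated by those of the $F_i$. Set
\[
F=F_p+tF_{p-1}+\dots+t^pF_0+t^{p+1}F'.
\]

Blow up $\PP^N\times\mathbb A^1_t$ along $Y\times\{0\}$. The central fiber consists of $\widetilde\PP$ and a $\PP^m$-bundle over $Y$, meeting transversally along $E$. The forms $\sum t^{p-i}F_i$ generate $(\cI_Y,t)^p(d)$, so they define a base point free linear system on the blowup. By Bertini's theorem, the strict transform $\mathcal X$ of $(F=0)$ is transverse to both components and to $E$. The term $t^{p+1}F'$ has no effect on this. Hence $\mathcal X$ is smooth along its central fiber, which is a reduced simple normal crossing divisor
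\[
\mathcal X_0=X'\cup Z .
\]
Here $X'\in|dH-pE|$ lies in $\widetilde\PP$, and $\pi\colon Z\to Y$ is a family of hypersurfaces of degree $p$ in $\PP^m$.

Put $K=\CC(Y)$, and let $\mathcal N=(\cI_Y/\cI_Y^2)\otimes K$ be the conormal space at the generic point. After dehomogenizing, $F_i$ has a class $\ini_i(F_i)\in\Sym^i\mathcal N$. The generic fiber of $\pi$ is the projective closure of the affine hypersurface
\begin{equation}\label{eq:fiber}
\ini_p(F_p)+\dots+\ini_0(F_0)=0
\end{equation}
in $\operatorname{Spec}\Sym\mathcal N\cong\mathbb A^m_K$.
\end{construction}

\begin{lemma}\label{lem:forms}
The varieties $X'$ and $Z$ are irreducible. Moreover $H^0(X',\Omega^g_{X'})=0$ and $H^0(Z,\Omega^g_Z)=\pi^*H^0(Y,\omega_Y)$.
\end{lemma}

\begin{proof}
The divisor $X'$ is nef and big, so $H^i(\widetilde\PP,\cO(-X'))=0$ for $i<N$ by Kawamata--Viehweg vanishing. Thus $X'$ is connected, and $H^g(X',\cO)=0$ because $g+1<N$. The fibers of $\pi$ are connected, so $Z$ is connected. The general fiber is a smooth Fano hypersurface, since $m\geq p$. Hence $R^i\pi_*\cO_Z=0$ for $i>0$ \cite[Thm.~7.1]{Kol86}, and $H^g(Z,\cO)=H^g(Y,\cO)$. We conclude by Hodge symmetry.
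\end{proof}

Let $\Lambda$ be an algebraic closure of $\CC(t)$, equipped with an extension of the $t$-adic valuation. It has value group $\QQ$ and residue field $\CC$. Let $X_\Lambda$ be the geometric generic fiber of $\mathcal X$. We call a valuation $w$ of $\Lambda(X_\Lambda)$ \emph{divisorial} if it extends the valuation of $\Lambda$ and its residue field $\kappa(w)$ has transcendence degree $n$ over $\CC$. The components $Z$ and $X'$ remain reduced and irreducible after every base change. They therefore define divisorial valuations $v$ and $v'$, with residue fields $\CC(Z)$ and $\CC(X')$.

\begin{lemma}\label{lem:valuations}
Every divisorial valuation $w$ has value group $\QQ$. If $w\neq v,v'$, then $\kappa(w)$ is ruled.
\end{lemma}

\begin{proof}
Lift a transcendence basis of $\kappa(w)$. This exhibits $w$ as a finite extension of a Gauss valuation, so its value group is $\QQ$ and $\kappa(w)$ is finitely generated over $\CC$. Consequently $\kappa(w)$ is already the residue field of the restriction of $w$ to $\Lambda'(X_{\Lambda'})$ for some finite extension $\Lambda'$ of $\CC(t)$.

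After base change to the valuation ring of $\Lambda'$, the model $\mathcal X$ has at worst singularities $xy=t'^{\,e}$ along $X'\cap Z$. Their standard resolution adds only ruled components. If the center of $w$ on this regular model is a component of the central fiber, we are done. Otherwise the center has codimension at least two. Then $\kappa(w)$ is ruled by Abhyankar's lemma, which says that an exceptional divisor over a regular scheme is ruled \cite[VI.1.2]{Kol96}.
\end{proof}

For a variety $V$ over an algebraically closed field of characteristic $0$, we consider three properties.
\begin{enumerate}
\item[(A)] Every finite order element of $\Bir(V)$ has order $1$ or $p$.
\item[(B)] Every dominant rational map from $V$ of degree less than $p$ is birational.
\item[(C)] No ruled variety maps dominantly to $V$ with degree less than $p$.
\end{enumerate}
The part of the next result that concerns (A) is the specialization argument of \cite{MaMu} and \cite[\S\S1--2]{CJS}, phrased with valuations.

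\begin{proposition}\label{prop:specialize}
In Construction~\ref{con:main}, assume that $H^0(Y,\omega_Y)\neq 0$ and that $Z$ satisfies \textup{(A)}, \textup{(B)} and \textup{(C)}. Then a very general hypersurface of degree $d$ in $\PP^N_\CC$ satisfies \textup{(A)} and \textup{(B)}.
\end{proposition}

\begin{proof}
The coefficients of $F$ are algebraically independent over $\QQ$. So, for any complex hypersurface $X$ of degree $d$ with algebraically independent coefficients, some field isomorphism $\Lambda\cong\CC$ carries $X_\Lambda$ to $X$. It therefore suffices to treat $X_\Lambda$. By Lemmas~\ref{lem:forms} and~\ref{lem:valuations} and property (C):
\begin{equation}\label{eq:unique}
\begin{gathered}
v\text{ is the only divisorial valuation whose residue field}\\
\text{is an extension of }\CC(Z)\text{ of degree less than }p .
\end{gathered}
\end{equation}

In particular, every $\Lambda$-automorphism $\phi$ of $\Lambda(X_\Lambda)$ fixes $v$, and we obtain a homomorphism $\Bir(X_\Lambda)\to\Bir(Z)$. Suppose $\phi\neq 1$ has finite order. Then $\phi(h)=\zeta h$ for some $h\neq 0$ and some root of unity $\zeta\neq 1$. After scaling $h$ by an element of $\Lambda$ we may assume $v(h)=0$, and then $\phi$ moves the residue of $h$. Thus the kernel of the homomorphism is torsion-free, and (A) follows.

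For (B), let $\Lambda\subset M\subset\Lambda(X_\Lambda)$ be a subfield of index $e<p$. Let $v=v_1,\dots,v_s$ be the extensions of $v|_M$ to $\Lambda(X_\Lambda)$. All are divisorial. The value groups equal $\QQ$ and the residue characteristic is $0$, so the fundamental equality for valued fields reads
\[
e=\sum_{i=1}^s\,[\kappa(v_i):\kappa(v|_M)] .
\]
Property (B) for $Z$ gives $\kappa(v|_M)=\kappa(v)=\CC(Z)$. Now \eqref{eq:unique} gives $s=1$, and so $e=1$.
\end{proof}

\section{Birational maps of the special fiber}\label{sec:fiber}

We first work on the generic fiber of $\pi$. Let $K\supset\CC$ be a field with an absolute value extending $|\cdot|$, whose residue field is a rational function field $k(y_1,\dots,y_g)$. A bar denotes reduction.

\begin{definition}\label{def:diagonal}
A polynomial $G\in K[U_1,\dots,U_m]$ is \emph{nearly diagonal} if
\[
G=\mu_1U_1^p+\dots+\mu_mU_m^p+\mu_0+R,
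\]
where:
\begin{itemize}
\item all $|\mu_j|=1$, and $\bar\mu_0=y_g$;
\item $\bar\mu_1,\dots,\bar\mu_m$ are distinct reduced monomials in $y_1,\dots,y_{g-1}$;
\item $R$ has degree at most $p$, and its coefficients have absolute value at most $|p|$.
\end{itemize}
\end{definition}

Fix such a $G$. Its reduction $\bar G$ is monic and linear in $y_g$, hence irreducible. The coefficient of $U_1^p$ in $G$ is a unit, so each element of $K[U]/(G)$ has a unique representative of degree less than $p$ in $U_1$. The Gauss norm of this representative is multiplicative, because $\bar G$ is irreducible. So $K[U]/(G)$ is a domain, and its fraction field $L$ carries an absolute value with residue field
\[
\bar L=k(y_1,\dots,y_{g-1},U_1,\dots,U_m).
\]

\begin{lemma}\label{lem:key}
Let $L'$ be a finite extension of $L$, with an absolute value extending that of $L$, such that $\bar L'/\bar L$ is separable. Then every $K$-embedding $\sigma\colon L\to L'$ satisfies
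\[
|\sigma(h)-h|\leq |p|^{1/(p-1)}\,|h|\qquad\text{for all }h\in L .
\]
\end{lemma}

\begin{proof}
Put $\delta_j=\sigma(U_j)-U_j$ and $\rho=\max_j|\delta_j|$. The elements $y_1,\dots,y_{g-1}$ are part of a $p$-basis of $\bar L$, and hence of its separable extension $\bar L'$. So $\bar\mu_1,\dots,\bar\mu_m$ are linearly independent over the $p$-th powers of $\bar L'$. Dividing by a largest $\delta_j^p$ and reducing, we find
\[
\Big|\sum_j\mu_j\delta_j^p\Big|=\rho^p .
\]
On the other hand $G(U+\delta)-G(U)=0$. On expanding, $\sum\mu_j\delta_j^p$ becomes a sum of terms $c\,U^I\delta^J$, where $|c|\leq|p|$ and $\delta^J$ has degree between $1$ and $p$. As $|U_j|=1$, this gives
\[
\rho^p\leq |p|\max(\rho,\rho^p).
\]
Therefore $\rho\leq|p|^{1/(p-1)}<1$.

Each $h\in K[U]/(G)$ is represented by a polynomial of Gauss norm $|h|$, so $|\sigma(h)-h|\leq\rho|h|$. The nonzero $h\in L$ that satisfy this inequality form a multiplicative group, so it holds on all of $L$.
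\end{proof}

\begin{proposition}\label{prop:generic}
Let $L$ be the function field of a nearly diagonal hypersurface over $K$.
\begin{enumerate}
\item Every $K$-automorphism of $L$ of finite order has order $1$ or $p$.
\item There is no field $K\subset M\subset L$ with $1<[L:M]<p$.
\item There is no extension $L'=T(\tau)$ of $L$ with $[L':L]<p$, where $K\subset T$ and $\tau$ is transcendental over $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\sigma$ have order $\ell>1$, and let $\zeta$ be a primitive $\ell$-th root of unity. By Hilbert's Theorem 90 there is $h\neq 0$ with $\sigma(h)=\zeta h$. Lemma~\ref{lem:key} gives $|\zeta-1|\leq|p|^{1/(p-1)}$. Now $|\zeta-1|=1$ unless $\ell=p^s$, in which case $|\zeta-1|=|p|^{1/(p^{s-1}(p-1))}$. Hence $\ell=p$.

(2) Suppose $1<e=[L:M]<p$, and let $L'$ be the Galois closure of $L/M$. The extension $L'/L$ is Galois of degree prime to $p$. So its residue extension, for any extension of the absolute value, has degree prime to $p$ and is separable. Choose $h\neq 0$ with $\Tr_{L/M}(h)=0$. Applying Lemma~\ref{lem:key} to the $e$ embeddings over $M$ gives
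\[
|h|=|eh|=|\Tr_{L/M}(h)-eh|<|h|,
\]
which is absurd.

(3) Suppose $e=[L':L]<p$, and extend the absolute value to $L'$. The residue extension has degree less than $p$, so it is separable. There is a relation $\sum_{i=0}^e c_i\tau^i=0$ with $c_i\in L$ not all zero. Choose $j$ with $|c_j\tau^j|$ maximal. Let $\ell>p$ be a prime, let $\zeta$ be a primitive $\ell$-th root of unity, and let $\sigma$ be the $T$-automorphism $\tau\mapsto\zeta\tau$. Applying $\sum_{s=0}^{\ell-1}\zeta^{-js}\sigma^s$ to the relation gives
\[
\sum_{s=0}^{\ell-1}\sum_{i=0}^{e}\zeta^{(i-j)s}\,\sigma^s(c_i)\,\tau^i=0 .
\]
By Lemma~\ref{lem:key}, replacing each $\sigma^s(c_i)$ by $c_i$ changes the sum by an element of absolute value less than $|c_j\tau^j|$. The new sum equals $\ell c_j\tau^j$, and $|\ell|=1$. This is a contradiction.
\end{proof}

To pass from the generic fiber to $Z$, we must show that the maps in question are maps over $Y$. We use the following standard consequence of big monodromy.

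\begin{lemma}\label{lem:monodromy}
Let $Y$ be a very general complete intersection of very ample divisors in a product $P$ of projective spaces. Assume that $g=\dim Y\geq 2$ and that $\omega_Y$ is very ample. Then every $g$-dimensional algebraic cycle on $Y\times Y$ acts on $H^0(Y,\omega_Y)$ by a scalar.
\end{lemma}

\begin{proof}
By the Lefschetz theorems, $H^g(Y,\CC)=H^g(P,\CC)\oplus V$, where $V$ is the vanishing cohomology for the last of the divisors. The space $V$ contains $H^0(Y,\omega_Y)$ and its conjugate, so $\dim V\geq 4$. The monodromy group of a Lefschetz pencil is Zariski dense in $\mathrm{Sp}(V)$ for $g$ odd. For $g$ even it is finite or Zariski dense in $\mathrm O(V)$ \cite[Th\'eor\`eme~4.4.1]{Del}. If it were finite, the Hodge structure on $V$ would be locally constant. The Picard--Lefschetz reflections would then preserve it, and the vanishing cycles would be Hodge classes. This is impossible, as $H^0(Y,\omega_Y)\neq 0$.

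So every finite index subgroup of the monodromy group acts irreducibly and nontrivially on $V$, and trivially on $H^g(P,\CC)$. Since $Y$ is very general, a cycle on $Y\times Y$ spreads out over a generically finite cover of the parameter space. Its action therefore commutes with such a subgroup. By Schur's lemma, it preserves $V$ and acts there by a scalar.
\end{proof}

\begin{proposition}\label{prop:Z}
In Construction~\ref{con:main}, assume that $Y$ is as in Lemma~\ref{lem:monodromy} and that $\omega_Y(-r)$ is globally generated. Assume also that \eqref{eq:fiber} is nearly diagonal for some absolute value on $K=\CC(Y)$ and some basis of $\mathcal N$. Then $Z$ satisfies \textup{(A)}, \textup{(B)} and \textup{(C)}.
\end{proposition}

\begin{proof}
Write $L=\CC(Z)$. Since $Y$ is not uniruled, any dominant map from a ruled variety to $Y$ contracts the ruling. So (C) follows from Proposition~\ref{prop:generic}(3). By the first two parts of that proposition, it remains to prove two claims: every automorphism of $L$ over $\CC$ fixes $K$ pointwise, and every subfield $\CC\subset M\subset L$ of index $e<p$ contains $K$.

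In the first case let $L'=L$, $e=1$, and let $\sigma_1$ be the automorphism. In the second, let $\sigma_1,\dots,\sigma_e$ be the $M$-embeddings of $L$ into its Galois closure $L'$ over $M$. In both cases $\omega\mapsto\sum_j\sigma_j^*\omega$ is the action on $H^0(Z,\Omega_Z^g)$ of a correspondence $\Gamma$ on $Z$. If $\eta$ is a relative hyperplane class of $\pi$, then
\[
\gamma\longmapsto\tfrac1p\,\pi_*\big(\eta^{m-1}\cdot\Gamma^*\pi^*\gamma\big)
\]
is given by an algebraic cycle on $Y\times Y$. By Lemma~\ref{lem:forms} it induces the same endomorphism of $H^0(Y,\omega_Y)=H^0(Z,\Omega^g_Z)$. So Lemma~\ref{lem:monodromy} provides $\lambda\in\CC$ with
\begin{equation}\label{eq:trace}
\sum_{j=1}^e\xi_j^*\omega=\lambda\,\xi^*\omega\quad\text{in }\Omega^g_{L'/\CC},\qquad\text{for all }\omega\in H^0(Y,\omega_Y).
\end{equation}
Here $\xi_j\in Y(L')$ is the point given by $\sigma_j|_K$, and $\xi\in Y(L')$ is given by the inclusion $K\subset L'$.

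Extend \eqref{eq:trace} linearly to $\omega\in H^0(Y,\omega_Y)\otimes L'$. Pullback along any of these points is evaluation at the point followed by an injective map, since the characteristic is $0$. There are at most $r+1$ distinct points among $\xi,\xi_1,\dots,\xi_e$, and $\omega_Y$ separates any $r+1$ points. If some $\xi_j\neq\xi$, we can thus choose $\omega$ that is nonzero at $\xi_j$ and vanishes at all the points different from $\xi_j$. Then \eqref{eq:trace} says that a positive multiple of $\xi_j^*\omega$ is zero, which is false. So every $\sigma_j$ is the identity on $K$. This proves both claims.
\end{proof}

\section{Applications to birational automorphisms of Fano hypersurfaces}\label{sec:applications}

It remains to find $Y$. We take a very general small perturbation of a variety that is parametrized by monomials.

\begin{lemma}\label{lem:hensel}
Let $Y$ be an irreducible variety of dimension $g$. Suppose that an open subset of $Y$ is cut out in affine space, with coordinates $y_1,\dots,y_g,x_1,\dots,x_c$, by $c$ equations whose coefficients have absolute value at most $1$ and whose reductions are
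\[
x_j-P_j(y_1,\dots,y_g,x_1,\dots,x_{j-1}),\qquad 1\leq j\leq c .
\]
Then $\CC(Y)$ has an absolute value extending $|\cdot|$, with residue field $k(y_1,\dots,y_g)$, for which the $x_j$ reduce to the solution of the reduced system.
\end{lemma}

\begin{proof}
The Jacobian matrix of the reduced system with respect to $x$ is unipotent. By Hensel's lemma, its solution lifts to the completion of $\CC(y_1,\dots,y_g)$ for the Gauss norm. The resulting point of $Y$ has $g$ algebraically independent coordinates, so it embeds $\CC(Y)$ in this completion.
\end{proof}

\begin{lemma}\label{lem:triangular}
Let $Y\subset\PP^N$ be as in Construction~\ref{con:main}. Let $K=\CC(Y)$ have an absolute value extending $|\cdot|$ with residue field $k(y_1,\dots,y_g)$, where $y_g$ is the reduction of an affine coordinate of $\PP^N$. Suppose there are a basis $u_1,\dots,u_m$ of $\mathcal N$ and forms $f_1,\dots,f_m\in H^0(\cI_Y^p(d))$ such that
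\[
\ini_p(f_j)=\mu_ju_j^p+(\text{terms in }u_1,\dots,u_j\text{ of degree less than }p\text{ in }u_j),
\]
where the $\mu_j$ reduce to distinct reduced monomials in $y_1,\dots,y_{g-1}$. Then the general forms $F_0,\dots,F_p$ can be chosen so that \eqref{eq:fiber} is nearly diagonal.
\end{lemma}

\begin{proof}
Let $\epsilon\in\CC^*$ be small, and put $U_j=\epsilon^ju_j$. First take $F_p=\sum_j\epsilon^{pj}f_j$ and $F_1=\dots=F_{p-1}=0$, and let $F_0$ be the given affine coordinate, homogenized to degree $d$. In the variables $U$, the term $\mu_ju_j^p$ of $\ini_p(f_j)$ contributes $\mu_jU_j^p$. Every other term acquires a positive power of $\epsilon$. So \eqref{eq:fiber} is nearly diagonal if $\epsilon$ is small enough. It stays nearly diagonal on a ball around $(F_0,\dots,F_p)$, and this ball contains general tuples.
\end{proof}

Below we list the reduced monomials in a given set of variables by increasing degree. Each nonconstant monomial in the list is then the product of a variable and an earlier monomial.

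\begin{proposition}\label{prop:ci}
Suppose $N=g+m$ and $d\geq pa+1$, where $a,g\geq 2$ and
\[
p\leq m\leq p^{g-1},\qquad am\geq N+1+r .
\]
Then a very general hypersurface of degree $d$ in $\PP^N_\CC$ satisfies \textup{(A)} and \textup{(B)}.
\end{proposition}

\begin{proof}
Use affine coordinates $y_1,\dots,y_g,x_1,\dots,x_m$. Choose equations $x_1-1$ and $x_j-x_iy_l$, with $i<j$, that set $x_1,\dots,x_m$ equal to the first $m$ reduced monomials in $y_1,\dots,y_{g-1}$. Homogenize them to degree $a$, and let $A_1,\dots,A_m$ be a very general small perturbation. Let $Y=(A_1=\dots=A_m=0)$. Then \eqref{eq:assumption} holds, and $\omega_Y(-r)=\cO_Y(am-N-1-r)$ is globally generated.

Give $K$ the absolute value of Lemma~\ref{lem:hensel}. Lemma~\ref{lem:triangular} applies, with $u_j$ the class of $A_j$ and $f_j$ the homogenization of $x_jA_j^p$ to degree $d$. We conclude by Propositions~\ref{prop:Z} and~\ref{prop:specialize}.
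\end{proof}

When $d=2p$, there is no degree left for the factor $x_j$ in $x_jA_j^p$. Instead we use a variety $Y$ that lies on many more quadrics than its codimension. The coefficients $\mu_j$ then arise as ratios of the differentials of these quadrics.

\begin{proposition}\label{prop:segre}
Suppose that $p=2$ and $N\geq 64$, or that $p$ is odd and $N\geq 3p+17$. Then a very general hypersurface of degree $2p$ in $\PP^N_\CC$ satisfies \textup{(A)} and \textup{(B)}.
\end{proposition}

\begin{proof}
\emph{Step 1: numerical choices.} For an integer $\alpha\geq 1$, put
\[
\beta=2\alpha+r+3,\qquad c=\alpha+r+2,\qquad N_\alpha=(\alpha+1)(\beta+1)-1 .
\]
Choose the largest $\alpha$ with $N_\alpha\leq N$. The hypothesis says that $\alpha\geq 4$ if $p=2$, and $\alpha\geq 2$ if $p$ is odd. In either case $\beta\leq p^\alpha$.

Take variables $s_1,\dots,s_\alpha$ and set $s_0=1$. Let $\mathcal S$ be the set of reduced monomials of degree at most $p$ in these variables, other than $s_0,\dots,s_{\alpha-1}$. Then
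\[
\#\mathcal S=\binom{\alpha+p}{p}-2\alpha\geq c .
\]
For $p=2$ this inequality reads $1+\binom\alpha2\geq\alpha+3$. For odd $p$ it follows from $\binom{\alpha+p}{p}\geq\binom{\alpha+p}{2}\geq 3\alpha+p$. Finally, $N_{\alpha+1}-N_\alpha=2\alpha+\beta+5$, so
\begin{equation}\label{eq:room}
N-N_\alpha\leq 2\alpha+\beta+4\leq 2\beta\leq c(\beta-1).
\end{equation}

\emph{Step 2: the variety $Y$.} On $\PP^\alpha\times\PP^\beta$, use affine coordinates $s_1,\dots,s_\alpha$ and $w_1,\dots,w_\beta$, and set $w_0=1$. For the $c$ indices $l$ with $\alpha<l<\beta$, choose equations $w_l-w_iw_j$, with $i,j<l$, such that $w_0,\dots,w_{\beta-1}$ become the first $\beta$ reduced monomials in $w_1,\dots,w_\alpha$. Homogenize them to bidegree $(1,2)$, and let $B_1,\dots,B_c$ be a very general small perturbation. Their common zero locus $Y$ is smooth and irreducible of dimension $g=2\alpha+1$, and $\omega_Y=\cO_Y(r+1,r)$. Lemma~\ref{lem:hensel} gives an absolute value on $K=\CC(Y)$ with residue field
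\[
k(s_1,\dots,s_\alpha,w_1,\dots,w_\alpha,w_\beta).
\]
The last variable $w_\beta$ plays the role of $y_g$.

Embed $Y\subset\PP^\alpha\times\PP^\beta\subset\PP^{N_\alpha}\subset\PP^N$ by the Segre embedding followed by a linear inclusion. Let $x_{il}$ be the Segre coordinates, with $x_{00}=1$, $x_{i0}=s_i$ and $x_{0l}=w_l$ in the affine chart. Let $z_1,\dots,z_{N-N_\alpha}$ be the remaining coordinates. For $0\leq i\leq\alpha$ and $1\leq j\leq c$, the product $s_iB_j$ has bidegree $(2,2)$, so it is the restriction of a quadric $B_{ij}$ in the Segre coordinates.

The ideal sheaf $\cI_Y$ is generated by the $z_h$, the $2\times 2$ minors of $(x_{il})$, and the $B_{ij}$. So $\cI_Y(2)$ is globally generated. The quadrics through $Y$ define a generically finite map on $\PP^N$. If $N>N_\alpha$, this is clear from the multiples of $z_1$. If $N=N_\alpha$, it holds because a general matrix with at least three rows and three columns is determined up to sign by its $2\times 2$ minors. Thus \eqref{eq:assumption} holds with $a=2$. Also $\omega_Y(-r)=\cO_Y(1,0)$ is globally generated, and $m\geq\alpha\beta\geq p$.

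\emph{Step 3: the forms $f_j$.} A basis of $\mathcal N$ is given by the classes of
\[
A_{il}=x_{il}-s_iw_l\quad(i,l\geq 1),\qquad B_1,\dots,B_c,\qquad z_1,\dots,z_{N-N_\alpha}.
\]
We order it as written, with the $A_{il}$ in lexicographic order. To each basis element we attach a form in $H^0(\cI_Y^p(2p))$ as follows.
\begin{itemize}
\item For $A_{il}$, consider the minor $\Delta_{il}=x_{i-1,l-1}x_{il}-x_{i-1,l}x_{i,l-1}$. With the convention $A_{0l}=A_{i0}=0$, its class in $\mathcal N$ is
\[
s_{i-1}w_{l-1}A_{il}+s_iw_lA_{i-1,l-1}-s_{i-1}w_lA_{i,l-1}-s_iw_{l-1}A_{i-1,l}.
\]
We take $A_{il}^{p-1}\Delta_{il}$, which has $\mu=s_{i-1}w_{l-1}$.
\item For $B_j$, note that the class of $B_{ij}$ is $s_iB_j$ plus a combination of the $A$'s. So a product $B_{i_1j}\cdots B_{i_pj}$ has $\mu=s_{i_1}\cdots s_{i_p}$. Since $\#\mathcal S\geq c$, we can give $B_1,\dots,B_c$ distinct coefficients $\mu\in\mathcal S$.
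\item For $z_h$, take $z_h^p$ times a monomial of degree $p$ in the Segre coordinates. This realizes every $\mu=\nu w_l$ with $\nu\in\mathcal S$ and $1\leq l\leq\beta-1$. By \eqref{eq:room}, we can give the $z_h$ distinct coefficients of this kind.
\end{itemize}
Each chosen $\mu$ has the form $\nu w_l$, where $\nu$ is a reduced monomial in the $s_i$ and $0\leq l\leq\beta-1$. The pairs $(\nu,l)$ are all different. Hence the $\mu$ reduce to distinct reduced monomials in $s_1,\dots,s_\alpha,w_1,\dots,w_\alpha$, and Lemma~\ref{lem:triangular} applies. Propositions~\ref{prop:Z} and~\ref{prop:specialize} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $d=2p$ is Proposition~\ref{prop:segre}. For $d>2p$, apply Proposition~\ref{prop:ci} with
\[
a=2,\qquad m=\Big\lceil\frac{N+1+r}{2}\Big\rceil,\qquad g=\Big\lfloor\frac{N-1-r}{2}\Big\rfloor .
\]
Note that $m\leq g+r+2$. If $p=2$ and $N\geq 10$, then $g\geq 4$ and $2\leq m\leq g+3\leq 2^{g-1}$. If $p$ is odd and $N\geq p+5$, then $g\geq 3$ and $p\leq m\leq g+p\leq p^{g-1}$.
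\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
Part (1) is Theorem~\ref{thm:main} for $p=2$, since a group of exponent two is abelian. For (2), a group that satisfies (A) for both $p=2$ and $p=3$ is torsion-free. Theorem~\ref{thm:main} thus covers $d=6$ with $n\geq 25$, and $d\geq 7$ with $n\geq 9$. For $d\geq 7$ and $n\in\{7,8\}$, use Theorem~\ref{thm:main} for $p=3$, and Proposition~\ref{prop:ci} with $a=3$ and $m=4$ for $p=2$. For $d\geq 7$ and $n\leq 6$ we have $d\geq n+1$, so $\Bir(X)=\Aut(X)$ is trivial \cite{Kol19,MM}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
We have $p\geq 3$ and $n\geq d\geq 2p+1\geq p+4$, so Theorem~\ref{thm:main} applies. Its first part shows that $X$ is not rational, because the Cremona group has elements of every order. Its second part then gives both assertions.
\end{proof}

\begin{remark}
The inequality $d\geq 2p$ is necessary for the fiber \eqref{eq:fiber} to be nearly diagonal when $Y$ is not a linear space. If $d<2p$, then $F_p$ vanishes on every secant line of $Y$. The line joining the generic point of $Y$ to a fixed general point of $Y$ then gives a nontrivial zero of $\ini_p(F_p)$ over $K$, while the top degree part of a nearly diagonal polynomial has no such zero. For $d=4$ and $d=5$ we are therefore restricted to $p=2$. In that case $Z$ is a quadric fibration, and so it does have birational involutions.
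\end{remark}

\begin{thebibliography}{99}

\bibitem{BZ} T.~Bandman and Yu.~G. Zarhin, \emph{Jordan groups, conic bundles and abelian varieties}, arXiv:1512.01744.

\bibitem{BDELU} F.~Bastianelli, P.~De~Poi, L.~Ein, R.~Lazarsfeld, and B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. 153 (2017), 2368--2393.

\bibitem{BBPZ} C.~B\"ohning, H.-C. Graf von Bothmer, A.~Pirutka, and Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem{CJS} N.~Chen, L.~Ji, and D.~Stapleton, \emph{Fano hypersurfaces with no finite order birational automorphisms}, arXiv:2208.07396.

\bibitem{CS} N.~Chen and D.~Stapleton, \emph{Fano hypersurfaces with arbitrarily large degrees of irrationality}, Forum Math. Sigma 8 (2020), e24.

\bibitem{Del} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{Fia} E.~Fiammengo, \emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972.

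\bibitem{GP} L.~Guerra and G.~P. Pirola, \emph{On rational maps from a general surface in $\PP^3$ to surfaces of general type}, Adv. Geom. 8 (2008), 289--307.

\bibitem{Hot} J.~Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem{Kol86} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986), 11--42.

\bibitem{Kol95} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. 8 (1995), 241--249.

\bibitem{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, Berlin, 1996.

\bibitem{Kol19} J.~Koll\'ar, \emph{The rigidity theorem of Fano--Segre--Iskovskikh--Manin--Pukhlikov--Corti--Cheltsov--de Fernex--Ein--Musta\c{t}\u{a}--Zhuang}, in Birational Geometry of Hypersurfaces, Springer, 2019, 129--164.

\bibitem{MM} H.~Matsumura and P.~Monsky, \emph{On the automorphisms of hypersurfaces}, J. Math. Kyoto Univ. 3 (1963), 347--361.

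\bibitem{MaMu} T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. 86 (1964), 668--684.

\bibitem{Mor} S.~Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. 15 (1975), 619--646.

\bibitem{Puk} A.~V. Pukhlikov, \emph{Birational geometry of Fano hypersurfaces of index two}, Math. Ann. 366 (2016), 721--782.

\bibitem{Sch} S.~Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. 32 (2019), 1171--1199.

\bibitem{Scu} S.~Scully, \emph{Rational morphisms between quasilinear hypersurfaces}, arXiv:1111.3869.

\bibitem{SV} C.~Shramov and V.~Vologodsky, \emph{Boundedness for finite subgroups of linear algebraic groups}, arXiv:2009.14485.

\bibitem{Tot} B.~Totaro, \emph{Birational geometry of quadrics in characteristic 2}, arXiv:math/0608098.

\end{thebibliography}

\end{document}
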